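\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\title{Cox rings of Richardson varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, the minimal model program shows that Schubert and Richardson varieties have finitely generated Cox rings. We prove this in every characteristic, and also for Bott--Samelson varieties, brick manifolds, and projected Richardson varieties. The main step is to find one basis of a polynomial ring over $\ZZ$ that contains a basis for the sections of every line bundle on a given Bott--Samelson variety, nef or not, over every field. In particular, the dimensions of these spaces count lattice points in polytopes that do not depend on the characteristic. We also determine the Picard group of every Richardson variety: it is free, and its rank is a coefficient of a Kazhdan--Lusztig $R$-polynomial.
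\end{abstract}

\maketitle

\section{Introduction}

The \emph{Cox ring} of a normal projective variety collects the sections of all of its Weil divisor classes. We study this ring for \emph{Richardson varieties}, the intersections of a Schubert variety with an opposite Schubert variety in a flag variety $G/P$. For a first example, take the lines in $\PP^3$ that meet a fixed line. They form a cone over a smooth quadric surface, with Picard group $\ZZ$ and class group $\ZZ^2$. The Cox ring is a polynomial ring in five variables, and the two small resolutions of the cone can be read off from its grading.

In characteristic zero, Schubert, Bott--Samelson, and Richardson varieties are log Fano \cite{AS,An,KS}. Their Cox rings are therefore finitely generated, by the theorem of Birkar, Cascini, Hacon, and McKernan \cite{BCHM}. In characteristic $p$, Schubert and Richardson varieties are among the principal examples of globally $F$-regular varieties \cite{LRT,KS}, and such varieties are again log Fano \cite{SS}. One expects every globally $F$-regular projective variety to have a finitely generated Cox ring. But the results of \cite{BCHM} are not available in characteristic $p$ beyond low dimensions, and to our knowledge the question has been open even for Schubert varieties.

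We answer it for all of these varieties. Let $k$ be an algebraically closed field, with no restriction on its characteristic, and let $G$ be a simply connected semisimple group of any type. The varieties in the following statement are defined in \S\ref{ssec:bs} and \S\ref{ssec:rich}.

\begin{thm}\label{thm:main}
Let $Y$ be a Bott--Samelson variety, a brick manifold, or a projected Richardson variety for $G$ over $k$. Then $Y$ has a finitely generated Cox ring. In particular, this holds for all Schubert and Richardson varieties in $G/P$, and for all positroid varieties.
\end{thm}

\begin{cor}\label{cor:mds}
In every characteristic, the following hold.
\begin{enumerate}
\item Bott--Samelson varieties and brick manifolds are Mori dream spaces.
\item If $E$ is a Weil divisor on a projected Richardson variety $Y$, then $\bigoplus_{r\ge0}\cO_Y(rE)$ is a finitely generated $\cO_Y$-algebra.
\item Every projected Richardson variety has a small projective $\QQ$-factorialization.
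\end{enumerate}
\end{cor}

Section~\ref{sec:rich} deduces both statements from a description of the Cox ring of a Bott--Samelson variety. Let $Z$ be the Bott--Samelson variety of a word of length $n$, not necessarily reduced. It is defined over $\ZZ$. It has boundary divisors $D_1,\ldots,D_n$, which form a basis of $\Pic Z$, and whose complement is an affine space with coordinates $z_1,\ldots,z_n$. Thus the sections of any line bundle are polynomials with bounded poles along the $D_l$. Order monomials lexicographically, with $z_1\succ\cdots\succ z_n$.

\begin{thm}\label{thm:basis}
There is a $\ZZ$-basis $\{\vartheta_\nu\}_{\nu\in\NN^n}$ of $\ZZ[z_1,\ldots,z_n]$, in which $\vartheta_\nu$ has leading term $z^\nu$, and there are functions $p_1,\ldots,p_n$ on $\RR_{\ge0}^n$, each a maximum of finitely many integral linear forms, with the following property. For every $k$ and every $m\in\ZZ^n$, the set
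\[
\{\vartheta_\nu:\ p_l(\nu)\le m_l\text{ for }l=1,\ldots,n\}
\]
is a basis of $H^0\big(Z_k,\cO(m_1D_1+\cdots+m_nD_n)\big)$.
\end{thm}

The proof, in Section~\ref{sec:cox}, gives a finite recursion for the functions $p_l$.

\begin{cor}\label{cor:indep}
The number $h^0(Z_k,\cO(\sum m_lD_l))$ does not depend on $k$. Neither do the effective and movable cones of $Z_k$.
\end{cor}

\begin{remark}
For nef line bundles, characteristic-free bases and vanishing theorems are due to Lakshmibai--Littelmann--Magyar \cite{LLM} and Lauritzen--Thomsen \cite{LT}. The difficulty lies outside the nef cone, where $h^0$ need not be an Euler characteristic. The higher cohomology does depend on $k$, as one sees by pulling back line bundles from $G/B$. In characteristic zero, the effective cone of $Z$ is studied in \cite{An}, and its global Okounkov bodies in \cite{ScSe}.
\end{remark}

\begin{remark}
The $\vartheta_\nu$ are theta functions of Gross, Hacking, Keel, and Kontsevich \cite{GHKK}, for the cluster structure that Shen and Weng put on Bott--Samelson cells \cite{SW}. Theta functions were related to Cox rings in \cite{GHKK,Ma}. In characteristic zero, their compatibility with boundary valuations is a general theorem of Cheung, Magee, Mandel, and Muller \cite{CMMM}, which yields bases of this kind over $\mathbb{C}$. Here we must also rule out cancellation modulo $p$. We do so by finding, for each $D_l$, a seed that is \emph{optimized} for it in the sense of \cite[\S9]{GHKK}. In that seed, the order of any function along $D_l$ is detected by the coefficients of its theta expansion.
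\end{remark}

\subsection*{Picard groups}
A Richardson variety is usually not factorial, so one would like to know which degrees of its Cox ring are line bundles. Buch computed the Picard group in cominuscule flag varieties not of type $E$ \cite{Bu}. Anderson and Payne showed that in general it is dual to the Chow group of curves, outside finitely many characteristics \cite{AP}. We compute it in all cases.

\begin{thm}\label{thm:pic}
Let $R\subseteq G/P$ be a Richardson variety of dimension $r$ over $k$, and let $R^\circ$ be the corresponding open Richardson variety. Define $d$ by
\[
\#R^\circ(\FF_q)=q^r-d\,q^{r-1}+\cdots.
\]
Then $\Pic R\cong\cO(R^\circ)^\times/k^\times\cong\ZZ^d$.
\end{thm}

The point count here is a Kazhdan--Lusztig $R$-polynomial, or its parabolic analogue \cite{KL,De}. The proof, in \S\ref{ssec:pic}, does not use cluster algebras.

\section*{Notation}

\begin{center}
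\begin{tabular}{rl}
$\NN$, $[a]_+$ & The nonnegative integers, and $\max(a,0)$\\
$a_{ij}$ & The Cartan integer $\langle\alpha_j,\alpha_i^\vee\rangle$\\
$(i_1,\ldots,i_n)$ & A fixed word in the simple roots\\
$l^-$, $l^+$ & The previous and next index $l'$ with $i_{l'}=i_l$, when these exist\\
$Z$, $D_l$, $v_l$ & The Bott--Samelson variety, a boundary divisor, and its valuation\\
$z_l$, $t_l$ & The two systems of coordinates on $Z$ (\S\ref{ssec:bs})\\
$x_c$, $b_{dc}$, $y_c$ & The variables, exchange matrix, and exchange ratios of a seed\\
$\Sigma_1,\ldots,\Sigma_n$ & The seeds of Definition~\ref{def:chain}
\end{tabular}
\end{center}

\section{Preliminaries}

We recall what we need about flag varieties, for which see \cite{Br}, and about cluster algebras, for which we follow the conventions of \cite{FZ4}.

\subsection{Principal minors}
Regard $G$ as a split group over $\ZZ$, with opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Write $\alpha_i$, $\omega_i$, and $P_i$ for the simple roots, fundamental weights, and minimal parabolic subgroups, so that $\alpha_i=\sum_ja_{ji}\omega_j$. Fix the homomorphisms $\varphi_i\colon\mathrm{SL}_2\to G$ of a pinning, and put
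\[
e_i(t)=\varphi_i\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
f_i(t)=\varphi_i\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
Let $\Delta_i\in\ZZ[G]$ be the function whose value on $U^-hU$ is $\omega_i(h)$, for $h\in T$.

\begin{fact}[see {\cite[Theorem 1.17]{FZ1}}]\label{fact:minors}
\leavevmode
\begin{enumerate}
\item For $j\ne i$, the function $\Delta_j$ is invariant under left and right multiplication by $\varphi_i(\mathrm{SL}_2)$.
\item There is a $2\times2$ matrix $M_i$ with entries in $\ZZ[G]$ such that, for $A,A'\in\mathrm{SL}_2$,
\[
\Delta_i\big(\varphi_i(A)\,g\,\varphi_i(A')\big)=\big(A\,M_i(g)\,A'\big)_{11},
\qquad \det M_i=\prod_{j\ne i}\Delta_j^{-a_{ji}}.
\]
\end{enumerate}
\end{fact}

Indeed, $M_i(g)$ is the block of $g$ on the weight spaces $\omega_i$ and $\omega_i-\alpha_i$ of the $i$th fundamental representation. Its determinant on $U^-hU$ is $(2\omega_i-\alpha_i)(h)$.

\subsection{Bott--Samelson varieties}\label{ssec:bs}
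Fix a word $(i_1,\ldots,i_n)$, and let $F_0=B\in G/B$. The \emph{Bott--Samelson variety} is
\[
Z=\{(F_1,\ldots,F_n)\in(G/B)^n:\ F_{l-1}\text{ and }F_l\text{ have the same image in }G/P_{i_l}\text{ for all }l\}.
\]
It is an iterated $\PP^1$-bundle. Let $D_l$ be the prime divisor where $F_{l-1}=F_l$, and let $v_l$ be the order of vanishing along $D_l$.

We use two standard charts. Put
\[
\sigma_l=\varphi_{i_l}\begin{pmatrix}z_l&-1\\1&0\end{pmatrix}.
\]
Setting $F_l=\sigma_1\cdots\sigma_lB$ identifies $\Af^n$ with $Z\setminus\bigcup D_l$. Hence the $D_l$ form a basis of $\Pic Z_k$, and
\begin{equation}\label{eq:sections}
H^0\Big(Z_k,\cO\big(\textstyle\sum m_lD_l\big)\Big)=\{f\in k[z]:\ v_l(f)\ge-m_l\text{ for all }l\}.
\end{equation}
Setting $F_l=f_{i_1}(t_1)\cdots f_{i_l}(t_l)B$ gives a second open immersion $\Af^n\to Z$. In this chart, $D_l$ has equation $t_l=0$.

\subsection{Brick manifolds and Richardson varieties}\label{ssec:rich}
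Let $P\supseteq B$ be parabolic, and let $u\le v$ be minimal coset representatives in the Weyl group. Write $C_v=BvP/P$ and $C^u=B^-uP/P$, with closures $X_v$ and $X^u$. The \emph{Richardson variety} and \emph{open Richardson variety} are
\[
R=X^u\cap X_v,\qquad R^\circ=C^u\cap C_v.
\]
They are irreducible of dimension $\ell(v)-\ell(u)$. A \emph{projected Richardson variety} is the image in $G/P$ of a Richardson variety in $G/B$. Every Richardson variety in $G/P$ is of this form.

The image of $F_n\colon Z\to G/B$ is $X_w$, where $w$ is the Demazure product of the word. The fiber $K$ over $wB$ is the \emph{brick manifold} of the word \cite{Es}. The group $U\cap wU^-w^{-1}$ acts on $Z$ and acts simply transitively on $C_w$, so
\begin{equation}\label{eq:brick}
\Af^{\ell(w)}\times K\cong F_n^{-1}(C_w),\quad\text{an open subset of }Z.
\end{equation}
In particular, $K$ is smooth and irreducible.

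\begin{fact}[\cite{Br,Es,KLS}]\label{fact:res}
Every projected Richardson variety $Y$ is normal, and there is a birational morphism $K\to Y$ from a brick manifold.
\end{fact}

For $Y=X^u\cap X_v\subseteq G/B$, one concatenates reduced words for $v$ and $u^{-1}w_0$ and uses the map $F_{\ell(v)}$. In general, $Y$ is the birational image of such a Richardson variety.

\subsection{Seeds and theta functions}
A \emph{seed} consists of algebraically independent variables $x_c$, each designated \emph{mutable} or \emph{frozen}, and an integer matrix $(b_{dc})$. The matrix has a row for every variable and a column for every mutable variable, and its mutable part is skew-symmetrizable. For mutable $c$, put $y_c=\prod_dx_d^{b_{dc}}$. \emph{Mutation} at $c$ replaces $x_c$ by $x_c'$, where
\[
x_cx_c'=\prod_dx_d^{[b_{dc}]_+}+\prod_dx_d^{[-b_{dc}]_+}.
\]
It negates row $c$ and column $c$, and adds $[b_{dc}]_+[b_{ce}]_+-[-b_{dc}]_+[-b_{ce}]_+$ to every other entry $b_{de}$. By \cite[Proposition 3.9]{FZ4}, its effect on the $y$'s is
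\begin{equation}\label{eq:ymut}
y_c'=y_c^{-1},\qquad y_d'=y_d\,y_c^{[b_{cd}]_+}(1+y_c)^{-b_{cd}}\quad(d\ne c).
\end{equation}

Fix a mutation class of seeds. We call the variables of these seeds, including the frozen ones, \emph{cluster variables}. Assume that the seeds have \emph{full rank}, meaning that the columns of the matrix are linearly independent. This property is preserved by mutation \cite[Lemma 3.2]{BFZ}.

\begin{fact}[{\cite[Proposition 11.2]{FZ2}}]\label{fact:laurent}
In any seed, every cluster variable is a Laurent polynomial with integer coefficients in which no frozen variable has a negative exponent.
\end{fact}

\begin{fact}[{\cite[Theorem 0.3 and \S3]{GHKK}}]\label{fact:theta}
There is a set $\Theta$ of rational functions, the \emph{theta functions} with finite Laurent expansion, with the following properties.
\begin{enumerate}
\item $\Theta$ contains $1$ and all cluster variables. A product of elements of $\Theta$ is a finite $\NN$-linear combination of elements of $\Theta$.
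\item In any seed, each $\vartheta\in\Theta$ has the form $x^\mu Q(y)$, where $Q$ is a polynomial with coefficients in $\NN$ and constant term $1$. We call $\mu$ the \emph{degree} of $\vartheta$ in that seed. Distinct elements of $\Theta$ have distinct degrees.
\item Under mutation at $c$, degrees change by the rule
\[
\mu'_c=-\mu_c,\qquad \mu'_d=\mu_d+[b_{dc}]_+\mu_c-b_{dc}\min(\mu_c,0)\quad(d\ne c).
\]
\end{enumerate}
\end{fact}

We apply these two facts only in characteristic zero. The resulting identities have integer coefficients, and we will reduce them modulo $p$.

\section{Signed words}\label{sec:words}

In this section we construct the seeds $\Sigma_1,\ldots,\Sigma_n$. Seeds of this kind were introduced in \cite{BFZ} and extended to arbitrary words in \cite{SW}. The mutation sequence joining them appears in \cite{GLS1,SW}. We include the verifications because Section~\ref{sec:cox} depends on the exact signs.

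Call the indices $1,\ldots,n$ \emph{letters}, and call $i_l$ the \emph{color} of the letter $l$.

\begin{defn}
A \emph{signed word} is a list of the $n$ letters in which every initial segment is an interval of integers. A letter is \emph{positive} if it is larger than all earlier letters, and \emph{negative} if it is smaller. The first letter is given either sign.
\end{defn}

A signed word has $n+1$ \emph{gaps}, counting its two ends. To a gap, attach the product $g=\sigma_p\sigma_{p+1}\cdots\sigma_q$, where $\{p,\ldots,q\}$ is the set of letters to its left. Thus $g=1$ at the first gap. Crossing a positive letter $l$ multiplies $g$ by $\sigma_l$ on the right, and crossing a negative letter $l$ multiplies it by $\sigma_l$ on the left.

The letters of color $i$ divide the gaps into runs, the \emph{chambers} of color $i$. For such a chamber $c$, put
\[
x_c=\Delta_i(g)\in\ZZ[z],
\]
where $g$ is attached to any gap of $c$. This is well defined by Fact~\ref{fact:minors}(1).

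Next we define a square matrix indexed by the chambers, as a sum of contributions from the letters. A letter of color $i$ and sign $\varepsilon$ has a chamber $c$ of color $i$ on its left and a chamber $e$ of color $i$ on its right. For each $j\ne i$, exactly one chamber $d$ of color $j$ \emph{passes over} the letter, in the sense that it contains both adjacent gaps. The letter contributes
\begin{equation}\label{eq:contrib}
\begin{aligned}
\varepsilon&\ \text{ to }b_{ec},&\qquad \tfrac12\varepsilon a_{ji}&\ \text{ to }b_{dc},&\qquad -\tfrac12\varepsilon a_{ji}&\ \text{ to }b_{de},\\
-\varepsilon&\ \text{ to }b_{ce},& -\tfrac12\varepsilon a_{ij}&\ \text{ to }b_{cd},& \tfrac12\varepsilon a_{ij}&\ \text{ to }b_{ed}.
\end{aligned}
\end{equation}
The resulting matrix is skew-symmetrizable, because the Cartan matrix is symmetrizable.

Now discard the chambers containing the first gap; their variables equal $1$. There remain $n$ chambers, one to the right of each letter. Declare such a chamber frozen if it contains the last gap, and mutable otherwise, and keep only the mutable columns. For a signed word $\mathbf w$, write $\Sigma(\mathbf w)$ for the resulting variables and matrix.

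\begin{defn}\label{def:chain}
For $1\le p\le n$, let
\[
\mathbf w_p=(p,\ p+1,\ \ldots,\ n,\ p-1,\ \ldots,\ 1),
\]
with first letter positive, and let $\Sigma_p=\Sigma(\mathbf w_p)$. One passes from $\mathbf w_p$ to $\mathbf w_{p+1}$ by making the first letter negative and then moving it past $p+1,\ldots,n$, one step at a time. We call the resulting sequence of signed words, from $\mathbf w_1$ to $\mathbf w_n$, the \emph{standard chain}.
\end{defn}

We start with $\Sigma_1$. Label each chamber by the letter on its left, so that the variables are
\[
x_l=\Delta_{i_l}(\sigma_1\cdots\sigma_l).
\]
The variable $x_l$ is mutable exactly when $l^+$ exists. By Fact~\ref{fact:minors}(2),
\begin{equation}\label{eq:triangular}
x_l\in z_l\,x_{l^-}+\ZZ[z_1,\ldots,z_{l-1}],
\end{equation}
where $x_{l^-}=1$ if $l^-$ does not exist. So the $x_l$ are algebraically independent generators of $\QQ(z)$. Part (1) of the next lemma is a form of the Chamber Ansatz \cite{BZ}.

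\begin{lemma}\label{lem:ansatz}
In $\Sigma_1$, the following hold over every field.
\begin{enumerate}
\item Let $l$ have color $i$, and let $d_j$ be the chamber of color $j\ne i$ passing over $l$. Then
\[
t_l=x_{l^-}^{-1}\,x_l^{-1}\prod_{j\ne i}x_{d_j}^{-a_{ji}}.
\]
\item For mutable $l$, we have $y_l=t_l/t_{l^+}$.
\end{enumerate}
In particular, the $t_l$ form a basis for the group of Laurent monomials in the $x_l$, and $\Sigma_1$ is a seed of full rank.
\end{lemma}

\begin{proof}
(1) Work over the function field. Suppose inductively that
\[
\sigma_1\cdots\sigma_{l-1}=f_{i_1}(t_1)\cdots f_{i_{l-1}}(t_{l-1})\,h\,u,\qquad h\in T,\ u\in U.
\]
Applying the principal minors gives $\omega_i(h)=x_{l^-}$ and $\omega_j(h)=x_{d_j}$. Write $u=e_i(s)u'$, with $u'$ in the unipotent radical of $P_i$. This radical is normalized by $\sigma_l$. Put $\zeta=z_l+s$, which is nonzero because $s$ does not involve $z_l$. A computation in $\mathrm{SL}_2$ gives
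\[
e_i(s)\,\sigma_l=f_i(\zeta^{-1})\,\alpha_i^\vee(\zeta)\,e_i(-\zeta^{-1}).
\]
Hence $hu\sigma_l\in f_i\big(\alpha_i(h)^{-1}\zeta^{-1}\big)\,h\alpha_i^\vee(\zeta)\,U$. This continues the induction, and it shows that $t_l=\alpha_i(h)^{-1}\zeta^{-1}$ and $x_l=x_{l^-}\zeta$. The formula follows from $\alpha_i(h)=x_{l^-}^2\prod_{j\ne i}x_{d_j}^{a_{ji}}$.

(2) We compare exponents. In color $i$, column $l$ has the entry $1$ in row $l^+$ and $-1$ in row $l^-$, as required. Let $d$ be a chamber of color $j\ne i$. For a letter $l'$ of color $i$, put $\chi(l')=1$ if $d$ passes over $l'$, and $\chi(l')=0$ otherwise. The letters $l$ and $l^+$ contribute $\frac12a_{ji}(\chi(l^+)-\chi(l))$ to $b_{dl}$. The letter at the left end of $d$ contributes $\frac12a_{ji}$ if it lies between $l$ and $l^+$. The letter at the right end contributes $-\frac12a_{ji}$ under the same condition. These two contributions also sum to $\frac12a_{ji}(\chi(l^+)-\chi(l))$. So $b_{dl}=a_{ji}(\chi(l^+)-\chi(l))$, which is the exponent of $x_d$ in $t_l/t_{l^+}$.

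Finally, $t_l$ is $x_l^{-1}$ times a Laurent monomial in $x_1,\ldots,x_{l-1}$, and the ratios $t_l/t_{l^+}$ are multiplicatively independent.
\end{proof}

\begin{lemma}\label{lem:flip}
Changing the sign of the first letter does not change $\Sigma(\mathbf w)$. Suppose next that a negative letter $p$ is immediately followed by a positive letter $q$, and that $\mathbf w'$ is obtained by exchanging them.
\begin{enumerate}
\item If $p$ and $q$ have different colors, then $\Sigma(\mathbf w')=\Sigma(\mathbf w)$.
\item Suppose that both have color $i$, and let $c_-,c,c_+$ be the chambers of color $i$ before, between, and after them. Then $\Sigma(\mathbf w')$ is the mutation of $\Sigma(\mathbf w)$ at $c$. For $\mathbf w$ we have $b_{cc_\pm}=-1$, and every other entry of row $c$ is nonnegative.
\end{enumerate}
\end{lemma}

\begin{proof}
Every entry to which the first letter contributes involves a discarded chamber. This proves the first claim.

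The exchange affects only the gap between $p$ and $q$. If $g$ is attached to the preceding gap, then the element attached to the middle gap changes from $\sigma_pg$ to $g\sigma_q$.

(1) Every chamber contains an unaffected gap, so the variables do not change. Let $p$ have color $i$ and adjacent chambers $c_\pm$, and let $q$ have color $j$ and adjacent chambers $d_\pm$. Only the entries linking $c_\pm$ to $d_\pm$ could change. In either order, \eqref{eq:contrib} shows that the two letters together contribute $-\frac12a_{ji}$ to $b_{d_-c_-}$, contribute $\frac12a_{ji}$ to $b_{d_+c_+}$, and contribute $0$ to $b_{d_-c_+}$ and $b_{d_+c_-}$. The transposed entries are determined by these.

(2) Let $d_j$ be the chamber of color $j\ne i$ passing over both letters. Only $p$ and $q$ contribute to row and column $c$, and they give
\[
b_{c_\pm c}=1,\qquad b_{d_jc}=a_{ji},\qquad b_{cc_\pm}=-1,\qquad b_{cd_j}=-a_{ij}.
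\]
Their remaining contributions are $-\frac12a_{ji}$ to $b_{d_jc_\pm}$ and $\frac12a_{ij}$ to $b_{c_\pm d_j}$. The exchange negates all of these contributions. So it negates row and column $c$, adds $a_{ji}$ to $b_{d_jc_\pm}$, and adds $-a_{ij}$ to $b_{c_\pm d_j}$. This is matrix mutation at $c$.

As for the variables, Fact~\ref{fact:minors}(2) gives
\[
\begin{pmatrix}\Delta_i(g)&\Delta_i(g\sigma_q)\\ \Delta_i(\sigma_pg)&\Delta_i(\sigma_pg\sigma_q)\end{pmatrix}
=\begin{pmatrix}1&0\\z_p&-1\end{pmatrix}M_i(g)\begin{pmatrix}1&z_q\\0&1\end{pmatrix}.
\]
Taking determinants, we obtain $x_c\,\Delta_i(g\sigma_q)=x_{c_-}x_{c_+}+\prod_{j\ne i}x_{d_j}^{-a_{ji}}$. This is the exchange relation.
\end{proof}

Thus the seeds of the standard chain lie in one mutation class. From now on, cluster variables and theta functions refer to this class.

\begin{cor}\label{cor:z}
Each $z_p$ is a cluster variable. For every seed $(x_c)$ of the standard chain, inverting the $x_c$ in $\ZZ[z]$ gives the Laurent polynomial ring $\ZZ[x_c^{\pm1}]$. In particular, the $x_c$ remain algebraically independent over every field.
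\end{cor}

\begin{proof}
In $\mathbf w_p$, the chamber to the right of the first letter has variable $\Delta_{i_p}(\sigma_p)=z_p$. By Fact~\ref{fact:laurent}, it follows that $\ZZ[x_c]\subseteq\ZZ[z]\subseteq\ZZ[x_c^{\pm1}]$.
\end{proof}

\section{The Cox ring of a Bott--Samelson variety}\label{sec:cox}

\subsection{A basis of the polynomial ring}
Here we use the two ends of the standard chain. The variables of $\Sigma_n$ are
\[
\bar x_l=\Delta_{i_l}(\sigma_l\cdots\sigma_n)\in z_l\,\bar x_{l^+}+\ZZ[z_{l+1},\ldots,z_n],
\]
where $\bar x_{l^+}=1$ if $l^+$ does not exist. So the lexicographic leading term of $\bar x_l$ is
\begin{equation}\label{eq:lead}
z_l\,z_{l^+}\,z_{l^{++}}\cdots.
\end{equation}
The proof of the next lemma follows \cite{GLS2}.

\begin{lemma}\label{lem:coprime}
In $\ZZ[z]$, each mutable variable of $\Sigma_1$ is relatively prime to each variable of $\Sigma_n$.
\end{lemma}

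\begin{proof}
We first show that each variable $x_c$ of either seed is irreducible in $\ZZ[z]$. A factor $f$ of $x_c$ is a unit in the Laurent ring of that seed, so it is a Laurent monomial up to sign. Since $f$ is a polynomial in the cluster variables $z_p$, Fact~\ref{fact:laurent} shows that its frozen exponents are nonnegative, and that it is a Laurent polynomial in every seed. If its exponent at a mutable index $d$ were negative, then after mutation at $d$ it would be a monomial divided by a positive power of a binomial, which is not a Laurent polynomial. So every factor of $x_c$ has nonnegative exponents, and $x_c$ is irreducible.

By \eqref{eq:triangular}, the last coordinate occurring in $x_l$ is $z_l$. By \eqref{eq:lead} and Fact~\ref{fact:minors}(1), the last coordinate occurring in any variable of $\Sigma_n$ is indexed by a letter that is the largest of its color. If $x_l$ is mutable, then $l$ is not such a letter. So the two irreducible polynomials are not associates.
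\end{proof}

\begin{prop}\label{prop:basis}
The set $\Theta\cap\ZZ[z]$ is a $\ZZ$-basis of $\ZZ[z]$. It can be indexed as $\{\vartheta_\nu\}_{\nu\in\NN^n}$, where $\vartheta_\nu$ has leading term $z^\nu$. The degree of $\vartheta_\nu$ in $\Sigma_n$ is an integral linear function of $\nu$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:z} and Fact~\ref{fact:theta}(1), each monomial $z^\nu$ is an $\NN$-linear combination of theta functions. Let $\vartheta$ be one that occurs, and expand everything in $\Sigma_1$. All coefficients are nonnegative, so no terms cancel. Since $z^\nu$ has no negative frozen exponents, neither does $\vartheta$. Thus $\vartheta$ is an element of $\ZZ[z]$ divided by a product of mutable variables of $\Sigma_1$. It is also an element of $\ZZ[z]$ divided by a product of variables of $\Sigma_n$. By Lemma~\ref{lem:coprime}, $\vartheta\in\ZZ[z]$. So $\Theta\cap\ZZ[z]$ spans $\ZZ[z]$.

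Extend leading terms multiplicatively to rational functions. By \eqref{eq:lead}, taking leading terms is an isomorphism from the group of Laurent monomials in $\bar x$ to the group of Laurent monomials in $z$.

We claim that each $y_c$ of $\Sigma_n$ has leading monomial $\prec1$. We may take all letters of $\mathbf w_n=(n,\ldots,1)$ to be negative. Its matrix is then the negative of the matrix computed in Lemma~\ref{lem:ansatz} for the reversed word $(i_n,\ldots,i_1)$. So if $c$ is the chamber between $l$ and $l^-$, then $y_c$ is $\bar x_{l^-}^{-1}$ times a Laurent monomial in the $\bar x_{l'}$ with $l'>l^-$. The claim follows from \eqref{eq:lead}.

By Fact~\ref{fact:theta}(2), a theta function of degree $\mu$ in $\Sigma_n$ therefore has the same leading term as $\bar x^\mu$. So the elements of $\Theta\cap\ZZ[z]$ are monic, with distinct leading monomials. They are thus linearly independent. Since they span, every $z^\nu$ is the leading monomial of one of them.
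\end{proof}

\subsection{Orders of vanishing}
We now work over $k$. A valuation $v$ on $k(z)$ is \emph{monomial} in a seed if
\[
v\Big(\sum\lambda_\mu x^\mu\Big)=\min\{v(x^\mu):\lambda_\mu\ne0\}
\]
for every nonzero Laurent polynomial over $k$ in the variables of that seed. The following proposition is the central step: it says that $\Sigma_l$ is optimized for $D_l$.

\begin{prop}\label{prop:opt}
The valuation $v_l$ is monomial in $\Sigma_l$. Its values on the variables of $\Sigma_l$ do not depend on $k$, and $v_l(y_c)\ge0$ for every mutable chamber $c$ of $\Sigma_l$.
\end{prop}

\begin{proof}
We prove the following for each signed word in the standard chain from $\mathbf w_1$ to $\mathbf w_l$.
\begin{enumerate}
\item[(a)] The valuation $v_l$ is monomial, and its values on the variables do not depend on $k$.
\item[(b)] For mutable $c$,
\[
v_l(y_c)=\begin{cases}-1&\text{if $c$ is the chamber of color $i_l$ on the left of the letter $l$,}\\
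\phantom{-}1&\text{if $c$ is the chamber of color $i_l$ on the right of the letter $l$,}\\
\phantom{-}0&\text{otherwise.}\end{cases}
\]
\end{enumerate}
This suffices, because $l$ is the first letter of $\mathbf w_l$, so the chamber on its left is discarded there.

For $\mathbf w_1$, both statements follow from Lemma~\ref{lem:ansatz}, since $v_l$ is the order of vanishing in $t_l$. A step that does not change the seed preserves them. So consider a mutation at $c$ as in Lemma~\ref{lem:flip}(2). It moves a negative letter $p<l$ past a positive letter $q$.

For (a), write $x_cx_c'=N$. Here $N$ is a sum of two distinct monomials not involving $x_c$, so $v_l(x_c')$ does not depend on $k$. After multiplication by a power of $x_c'$, a Laurent polynomial in the new seed has the form
\[
f=\sum_{r\ge0}f_r\,(x_c')^r=\sum_{r\ge0}f_rN^rx_c^{-r},
\]
where the $f_r$ are Laurent polynomials in the other variables. The summands on the right have no monomials in common. So $v_l(f)=\min_rv_l(f_r(x_c')^r)$, which proves (a).

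For (b), note that (a) gives $v_l(1+y_c)=\min(0,v_l(y_c))$. Suppose that $q\ne l$. Then $v_l(y_c)=0$, and by \eqref{eq:ymut} no value $v_l(y_d)$ changes. The chambers adjacent to the letter $l$ do not change either.

Suppose that $q=l$. Then $v_l(y_c)=v_l(1+y_c)=-1$. By \eqref{eq:ymut} and Lemma~\ref{lem:flip}(2), the mutation multiplies $y_{c_\pm}$ by $1+y_c$. It multiplies each $y_d$ with $d\notin\{c_-,c,c_+\}$ by a power of $y_c/(1+y_c)$, which has valuation $0$. So the values on $(c_-,c,c_+)$ change from $(0,-1,1)$ to $(-1,1,0)$, and all others stay the same. Here we ignore the entry of any chamber that is not mutable. The letter $l$ now lies between $c_-$ and $c$, so (b) holds.
\end{proof}

Define $p_l(\nu)=-v_l(x^\mu)$, where $\mu$ is the degree of $\vartheta_\nu$ in $\Sigma_l$. By Proposition~\ref{prop:opt}, this integer does not depend on $k$.

\begin{prop}\label{prop:indep}
For every nonzero $f=\sum\lambda_\nu\vartheta_\nu\in k[z]$ and every $l$,
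\[
-v_l(f)=\max\{p_l(\nu):\lambda_\nu\ne0\}.
\]
\end{prop}

\begin{proof}
Expand in $\Sigma_l$. By Corollary~\ref{cor:z}, the expansions of Fact~\ref{fact:theta}(2) remain valid over $k$. Write $\mu'\le\mu$ if $x^{\mu-\mu'}$ is a product of nonnegative powers of the $y_c$. This is a partial order, since the seed has full rank. By Proposition~\ref{prop:opt}, $\mu'\le\mu$ implies $v_l(x^{\mu'})\le v_l(x^\mu)$.

Let $A$ be the set of degrees of the $\vartheta_\nu$ with $\lambda_\nu\ne0$, and let $a$ be the least value of $v_l(x^\mu)$ for $\mu\in A$. Every monomial of $f$ has valuation at least $a$. Among the $\mu\in A$ with $v_l(x^\mu)=a$, choose one that is minimal for $\le$, say the degree of $\vartheta_\nu$. If $x^\mu$ occurs in a theta function of degree $\mu'\in A$, then $\mu'\le\mu$. This forces $v_l(x^{\mu'})=a$, and so $\mu'=\mu$. Hence the coefficient of $x^\mu$ in $f$ is exactly $\lambda_\nu$, which is nonzero in $k$. Since $v_l$ is monomial, $v_l(f)=a$.
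\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
By Propositions~\ref{prop:basis} and~\ref{prop:indep} and Equation~\eqref{eq:sections}, the stated set is a basis. It remains to describe $p_l$.

The map $\nu\mapsto p_l(\nu)$ is a composition of three maps: the linear map giving the degree in $\Sigma_n$, the maps of Fact~\ref{fact:theta}(3) along the standard chain back to $\Sigma_l$, and an integral linear form. So $p_l$ extends to a continuous function on $\RR^n_{\ge0}$ that is integral linear on each cone of a finite rational fan.

Comparing leading terms shows that $\vartheta_{\nu+\nu'}$ occurs in $\vartheta_\nu\vartheta_{\nu'}$ with coefficient $1$. Proposition~\ref{prop:indep} then gives
\[
p_l(\nu+\nu')\le-v_l(\vartheta_\nu\vartheta_{\nu'})=p_l(\nu)+p_l(\nu').
\]
By homogeneity and continuity, $p_l$ is convex on $\RR^n_{\ge0}$. It is therefore the maximum of the linear forms with which it agrees on the full-dimensional cones.
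\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:indep}]
The statements about $h^0$ and the effective cone are immediate from Theorem~\ref{thm:basis}. An effective class $L$ has no fixed component exactly when $h^0(L-E)<h^0(L)$ for every nonzero effective class $E$. So the function $h^0$ also determines the movable cone.
\end{proof}

\subsection{Finite generation}
By \eqref{eq:sections}, the Cox ring of $Z_k$ is the subring
\[
\bigoplus_{m\in\ZZ^n}H^0\Big(Z_k,\cO\big(\textstyle\sum m_lD_l\big)\Big)\,s^m\ \subseteq\ k[z][s_1^{\pm1},\ldots,s_n^{\pm1}].
\]
It has the basis $\vartheta_\nu s^m$, indexed by the monoid
\[
\Gamma=\{(\nu,m)\in\NN^n\times\ZZ^n:\ p_l(\nu)\le m_l\text{ for all }l\}.
\]

\begin{thm}\label{thm:fg}
The monoid $\Gamma$ is finitely generated. If $\Gamma_0$ generates $\Gamma$, then the elements $\vartheta_\nu s^m$ with $(\nu,m)\in\Gamma_0$ generate the Cox ring of $Z_k$, for every $k$.
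\end{thm}

\begin{proof}
By Theorem~\ref{thm:basis}, $\Gamma$ is the set of lattice points of a rational polyhedral cone, so Gordan's lemma applies.

Write a given $(\nu,m)\in\Gamma$ as a sum of elements of $\Gamma_0$, and multiply the corresponding elements of the Cox ring. The product is $fs^m$, where $f$ has leading term $z^\nu$. So $(f-\vartheta_\nu)s^m$ is a linear combination of elements $\vartheta_{\nu'}s^m$ with $(\nu',m)\in\Gamma$ and $z^{\nu'}\prec z^\nu$. The lexicographic order is a well-ordering of $\NN^n$, so the result follows by induction.
\end{proof}

\begin{example}
Let $G=\mathrm{SL}_3$ and take the word $(1,2,1)$. Then $Z$ is the blowup of the flag threefold along a Schubert curve. The variables of $\Sigma_1$ are $z_1$, $z_2$, and $x_3=z_1z_3-z_2$, and
\[
z_1=\frac1{t_1},\qquad z_2=\frac1{t_1t_2},\qquad z_3=\frac{t_1+t_3}{t_2t_3},\qquad x_3=\frac1{t_2t_3}.
\]
Both $z_1z_3$ and $z_2$ have a pole along $D_1$, but their difference does not. So the monomials $z^\nu$ would not satisfy Theorem~\ref{thm:basis}. The theta functions are
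\[
\vartheta_\nu=x_3^{\,r}\,z_1^{\nu_1-r}z_2^{\nu_2}z_3^{\nu_3-r},\qquad r=\min(\nu_1,\nu_3),
\]
and we find $p_1=\nu_2+[\nu_1-\nu_3]_+$, $p_2=\nu_2+\nu_3$, and $p_3=\nu_3$. The Cox ring has seven generators: $s_1,s_2,s_3$, and one for each of $z_1,z_2,z_3,x_3$.
\end{example}

\section{Divisors on Richardson varieties}\label{sec:rich}

\subsection{Cox rings}
Let $Y$ be a normal variety, not necessarily complete. For a list $\mathbf E=(E_1,\ldots,E_r)$ of Weil divisors, put
\[
S(Y;\mathbf E)=\bigoplus_{m\in\ZZ^r}H^0\Big(Y,\cO\big(\textstyle\sum m_jE_j\big)\Big)\,s^m.
\]
We say that $Y$ \emph{has a finitely generated Cox ring} if $S(Y;\mathbf E)$ is finitely generated for some list $\mathbf E$ that generates $\Cl Y$. For projective $Y$, the usual $\Cl Y$-graded Cox ring is a quotient of this algebra. The next lemma is standard, and its proof does not depend on the characteristic.

\begin{lemma}\label{lem:transfer}
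Suppose that $Y$ has a finitely generated Cox ring. Then $S(Y;\mathbf E')$ is finitely generated for every list $\mathbf E'$. Moreover, a normal variety $Y'$ has a finitely generated Cox ring in each of the following cases:
\begin{enumerate}
\item $Y'$ is an open subset of $Y$;
\item $Y\cong\Af^r\times Y'$;
\item $Y$ is an open subset of $Y'$ whose complement has codimension at least $2$;
\item there is a proper birational morphism $Y\to Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf E$ be as in the definition. Each member of $\mathbf E'$ is linearly equivalent to a combination of members of $\mathbf E$, so $S(Y;\mathbf E,\mathbf E')$ is a Laurent polynomial ring over $S(Y;\mathbf E)$. Its subring $S(Y;\mathbf E')$ is the ring of invariants of a torus, and hence is finitely generated.

In all four cases, $\Cl Y'$ is a quotient of $\Cl Y$.

For (1), let $\mathbf E'$ be a list of divisors on $Y'$, extended to $Y$ by taking closures. Let $\mathbf H$ list the prime divisors of $Y$ that miss $Y'$. Inverting their canonical sections in $S(Y;\mathbf E',\mathbf H)$ gives a Laurent polynomial ring over $S(Y';\mathbf E')$. So the latter ring is finitely generated.

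For (2), pulling divisors back from $Y'$ replaces $S(Y';\mathbf E')$ by a polynomial ring over it. In case (3), the two varieties have the same divisors and the same sections. In case (4), the morphism is an isomorphism over an open subset of $Y'$ whose complement has codimension at least $2$, so (1) and (3) apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For Bott--Samelson varieties this is Theorem~\ref{thm:fg}. For brick manifolds it follows from \eqref{eq:brick} and parts (1) and (2) of Lemma~\ref{lem:transfer}. For projected Richardson varieties it then follows from Fact~\ref{fact:res} and part (4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mds}]
The varieties in (1) are smooth and projective, so (1) follows from the characterization of Mori dream spaces by their Cox rings \cite[Proposition 2.9]{HK}.

For (2), let $Y'\subseteq Y$ be open and affine. By Lemma~\ref{lem:transfer}, the $\ZZ$-graded algebra $S(Y';E)$ is finitely generated. Hence so is its part in nonnegative degrees.

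For (3), the relative Proj of the algebra in (2) is a small projective modification of $Y$ on which $E$ becomes $\QQ$-Cartier \cite[Lemma 6.2]{KM}. It again has a finitely generated Cox ring, by parts (1) and (3) of Lemma~\ref{lem:transfer}. So we may repeat the construction for each of finitely many generators of $\Cl Y$.
\end{proof}

\subsection{Picard groups}\label{ssec:pic}
Let $R=X^u\cap X_v\subseteq G/P$, and consider its open subsets
\[
R_+=C^u\cap X_v,\qquad R_-=X^u\cap C_v,\qquad R_+\cap R_-=R^\circ.
\]
Let $\Omega=uB^-P/P$, an affine neighborhood of $uP$. We use the following local product structure, due to Kazhdan and Lusztig.

\begin{fact}[see {\cite[Lemma A.4]{KL}}]\label{fact:kl}
There is a subgroup $U_u\subseteq U$, isomorphic to $\Af^{\ell(u)}$ as a variety, such that the action map $U_u\times C^u\to\Omega$ is an isomorphism. It restricts to isomorphisms
\[
U_u\times R_+\cong\Omega\cap X_v,\qquad U_u\times R^\circ\cong\Omega\cap C_v.
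\]
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:pic}]
Each of $R_\pm$ is a normal affine variety that is contracted to a point by a one-parameter subgroup of $T$. So its units are constant and its Picard group is trivial \cite[\S10]{Fo}. Taking transition functions therefore gives
\[
\Pic(R_+\cup R_-)\cong\cO(R^\circ)^\times/k^\times.
\]
The complement of $R_+\cup R_-$ in $R$ is a union of varieties $X^{u'}\cap X_{v'}$ with $u'>u$ and $v'<v$, so it has codimension at least $2$. Since $R$ is normal, the restriction map $\Pic R\to\Pic(R_+\cup R_-)$ is injective.

To prove surjectivity, let $f$ be a unit on $R^\circ$. Pull it back to a rational function on $U_u\times R_+\cong\Omega\cap X_v$, and let $E$ be the closure in $X_v$ of the divisor of this function. The components of $E$ miss $C_v$. They are therefore Schubert varieties, and $E$ is $B$-stable. So the locus where $E$ is Cartier is open and $B$-stable, and it contains $uP$. It must then contain every cell $C_w$ with $u\le w\le v$, because the closure of such a cell contains $uP$. These cells cover $R$. Hence $E$ restricts to a Cartier divisor on $R$. This divisor has equation $f$ on $R_+$ and equation $1$ on $R_-$, which proves surjectivity.

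It remains to find the rank. The complement $H$ of the affine open subset $\Omega\cap C_v$ in $C_v\cong\Af^{\ell(v)}$ is empty or of pure codimension $1$. By Fact~\ref{fact:kl}, $\cO(R^\circ)^\times/k^\times$ is the free abelian group on the irreducible components of $H$. All of these varieties are defined over $\ZZ$, and
\[
\#H(\FF_q)=q^{\ell(v)}-q^{\ell(u)}\,\#R^\circ(\FF_q)=d\,q^{\ell(v)-1}+\cdots.
\]
Let $q$ run through the powers of $p$ for which all geometric components of $H$ are defined over $\FF_q$. The Lang--Weil estimate shows that $H$ has exactly $d$ geometric components in characteristic $p$. This holds for every $p$, so by spreading out it also holds in characteristic zero.
\end{proof}

\begin{cor}
Let $e$ be the number of atoms plus the number of coatoms of the interval $[u,v]$ in the Bruhat order on minimal coset representatives. Then $\Cl R$ has rank $e-d$, and $R$ is $\QQ$-factorial if and only if $e=2d$.
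\end{cor}

\begin{proof}
By Fact~\ref{fact:kl}, $\Af^{\ell(u)}\times R^\circ$ is open in an affine space, so $\Cl R^\circ=0$. The complement of $R^\circ$ in $R$ consists of $e$ prime divisors. So there is an exact sequence
\[
0\to\cO(R^\circ)^\times/k^\times\to\ZZ^e\to\Cl R\to0.
\]
Now compare the rank of $\Cl R$ with that of its subgroup $\Pic R$.
\end{proof}

For the quadric cone of the introduction, $e=3$ and $d=1$.

\subsection{A conjecture for Kac--Moody groups}
Richardson varieties of symmetrizable Kac--Moody groups are also log Fano in characteristic zero \cite{KS}. Our reduction to Bott--Samelson varieties uses the longest element of the Weyl group, through Fact~\ref{fact:res}, so it does not apply to them. We expect the conclusion to hold nonetheless.

\begin{conj}
Richardson varieties of symmetrizable Kac--Moody groups have finitely generated Cox rings in every characteristic.
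\end{conj}

\end{document}
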